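\documentclass[10pt]{amsart}
\usepackage{amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathbb X}
\newcommand{\Y}{\mathbb Y}
\newcommand{\W}{\mathscr W^{1,p}}
\newcommand{\G}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\step}[2]{\smallskip\noindent\textbf{\textit{Step #1}}. \textit{#2}.}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[Cellular Sobolev Mappings]{Cellular Sobolev Mappings\\ of three-dimensional domains and manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

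\begin{abstract}
By a theorem of Armentrout and Siebenmann, the uniform limits of homeomorphisms between 3-manifolds are the cellular mappings. We prove the Sobolev counterpart. Every cellular mapping of class $\W$, $2<p<\infty$, between bounded open subsets of $\R^3$ is a uniform and $\W$-strong limit of piecewise affine homeomorphisms. The Jacobian may vanish on a set of positive volume, and no approximating sequence of bounded energy is assumed to exist. This extends to dimension three the theorem of Iwaniec and Onninen on monotone Sobolev mappings. As an application, $p$-harmonic type energies with $p\geqslant3$ attain their minimum among cellular mappings with given boundary values, and this minimum equals the infimum among homeomorphisms.
\end{abstract}

\maketitle

\section{Introduction}

A deformation of an elastic body ought to be injective. However, a sequence of homeomorphisms that minimizes an energy such as $\int|Dh|^p$ may converge to a mapping that squeezes a part of the body. The class of homeomorphisms must therefore be enlarged. The larger class should be described by a property of the mapping itself, and the enlargement should not lower the energy.

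In the plane this was achieved by Iwaniec and Onninen \cite{IO}. Youngs \cite{Yo} had identified the uniform limits of homeomorphisms between surfaces with the monotone mappings, those with connected fibers. Iwaniec and Onninen proved that a monotone mapping of class $\W$, $1<p<\infty$, is also a limit of homeomorphisms in the Sobolev norm. They closed their paper by proposing cellular mappings for the same role in higher dimensions. Onninen and Pankka \cite{OP} singled out the corresponding three-dimensional approximation theorem as the missing justification for this proposal. We prove that theorem for $p>2$.

\medskip
\textbf{Cellular Mappings.} In space, connected fibers do not suffice. There are monotone Lipschitz mappings having a circle as a fiber \cite{KO}, and these are not limits of homeomorphisms.

\begin{definition}
A continuous surjection between 3-manifolds is \emph{cellular} if it is proper and each fiber is the intersection of a sequence of closed 3-cells, each containing the next in its interior.
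\end{definition}

\begin{theorem}[Armentrout \cite{Ar}, Siebenmann \cite{Si}]\label{AS}
Let $f\colon\X\to\Y$ be a cellular mapping between metric 3-manifolds without boundary, and let $\delta\colon\Y\to(0,\infty)$ be continuous. Then there is a homeomorphism $h$ of $\X$ onto $\Y$ with $\dist(h,f)<\delta\circ f$.
\end{theorem}

This theorem says nothing about the derivatives of $h$, however regular $f$ may be.

\medskip
\textbf{Sobolev Variant of the Armentrout--Siebenmann Theorem.}

\begin{theorem}\label{main}
Let $\X,\Y\subset\R^3$ be bounded open sets and $2<p<\infty$. A continuous mapping $f\colon\X\to\Y$ of class $\W$ is cellular if and only if there are mappings $h_j$ such that
\begin{itemize}
\item[(i)] $h_j$ is a locally finite piecewise affine homeomorphism of $\X$ onto $\Y$,
\item[(ii)] $h_j\to f$ uniformly on $\X$,
\item[(iii)] $h_j\to f$ strongly in $\W(\X,\R^3)$,
\item[(iv)] $h_j-f\in\W_\circ(\X,\R^3)$, and $h_j-f$ tends to zero at $\partial\X$.
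\end{itemize}
\end{theorem}

The range $p>2$ corresponds to the planar range $p>1$; both read $p>n-1$. The next statement allows a part of the body to be squeezed into the boundary of the target.

\begin{theorem}\label{bdry}
Let $\X,\Y\subset\R^3$ be bounded Lipschitz domains and $2<p<\infty$. Let $f\colon\overline\X\to\overline\Y$ be a uniform limit of homeomorphisms of $\overline\X$ onto $\overline\Y$. If $f\in\W(\X)$ and $f|_{\partial\X}\in\W(\partial\X)$, then there are $h_j$ satisfying \textup{(i)--(iv)}.
\end{theorem}

Closed manifolds and variational problems are treated in Section \ref{Appl}.

\begin{remark}
When $f$ is a homeomorphism, Theorem \ref{main} is the Ball--Evans approximation problem. It was solved in the plane in \cite{IKO,HP}, and very recently in dimension three, for all $1\leqslant p<\infty$, by OpenAI \cite{OA1,OA2}. We do not use that solution. Piecewise affine homeomorphisms can in turn be approximated by diffeomorphisms \cite{CDV}.

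The paper \cite{OA2} is the closest earlier work, and several devices used below appear there: affine replacement at points of full rank, a convex potential that presses the target onto a two-dimensional polyhedron, and families of walls whose circles of intersection are removed by cutting and pasting.
\end{remark}

\begin{remark}
The new difficulty is that the preimage of a plane under $f$ need not be a surface. Theorem \ref{AS} supplies surfaces close to it, but because of knotting they may cross a segment far more often than $f$ crosses the plane. Kneser's finiteness argument \cite{Kn} shows that only boundedly many of a large family of parallel planes are affected (Proposition \ref{Kneser}). This gives homeomorphisms with controlled energy on a grid of segments. Surgery on level surfaces turns that into control in the volume (Proposition \ref{surgery}). Both facts enter an induction on the dimension of the set over which the mapping is not yet a piecewise affine homeomorphism.
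\end{remark}

\section{Topological Preliminaries}

From now on $2<p<\infty$, and $\X,\Y\subset\R^3$ are bounded open sets. Polyhedra, triangulations and piecewise affine (PL) mappings are locally finite. The letter $C$ denotes constants depending only on $p$. We use the classical topology of dimension three \cite{Mo}, in particular Alexander's theorem that a PL sphere in $\R^3$ bounds a PL ball.

\subsection*{Limits of Homeomorphisms}

\begin{lemma}\label{limits}
A continuous mapping $g\colon\X\to\Y$ is cellular if and only if it is a uniform limit of homeomorphisms of $\X$ onto $\Y$.
\end{lemma}

\begin{proof}
One direction is Theorem \ref{AS}. For the other, let $B(y,3r)\Subset\Y$ and let $h$ be a homeomorphism with $|h-g|<r$. Then
\[
g^{-1}(B(y,r))\subset h^{-1}(\overline B(y,2r))\subset g^{-1}(B(y,3r)),
\]
and the middle set is a closed 3-cell. Hence $g$ is proper and onto, with cellular fibers.
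\end{proof}

Consequently, compositions of cellular mappings are cellular, and so are their uniform limits with values in $\Y$. Preimages of connected sets are connected.

We call $g$ \emph{regular over} an open set $O\subset\Y$ if $g\colon g^{-1}(O)\to O$ is a PL homeomorphism. The complement of the largest such set is the \emph{singular set} $\Sigma(g)$. A cellular mapping $\tilde g$ is a \emph{modification of $g$ over $O$} if $\tilde g^{-1}(O)=g^{-1}(O)$ and $\tilde g=g$ outside this set.

\begin{lemma}\label{relative}
Let $g$ be cellular, let $O$ be a neighborhood of $\Sigma(g)$, and let $\delta>0$ be continuous on $\Y$. Then some PL homeomorphism $h$ with $|h-g|<\delta\circ g$ is a modification of $g$ over $O$.
\end{lemma}

\begin{proof}
Apply Theorem \ref{AS} over a smaller neighborhood, with a tolerance that vanishes at its boundary. Then apply the relative PL approximation theorem for homeomorphisms of 3-manifolds \cite{Bi,Ham}.
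\end{proof}

\subsection*{Two Kinds of Energy}

The \emph{volume energy} is $\|Dg\|^p=\int_\X|Dg|^p$. A \emph{line energy} is determined by a closed one-dimensional polyhedron $\G\subset\X$ and a weight $\omega>0$ that is constant on each edge:
\[
\|Dg\|^p=\int_\G|Dg|^p\,\omega\,ds .
\]
Here $g$ is absolutely continuous on the edges, and $Dg$ is the derivative along them.

Fix one of these energies, and let $g$ be cellular of finite energy. We say that $g$ \emph{can be approximated} by mappings of some kind if, for every $\eps>0$ and every continuous $\delta>0$ on $\Y$, there is a cellular $\tilde g$ of that kind with
\[
|\tilde g-g|<\delta\circ g,\qquad \|D\tilde g-Dg\|<\eps .
\]
This relation is transitive. Two observations will be used without further mention.

First, approximation can be \emph{localized}. Approximate $g\colon g^{-1}(O)\to O$ with $\delta\leqslant\frac12\dist(\cdot,\partial O)$, and extend the result by $g$. This gives a modification over $O$. It has finite energy, because $\tilde g-g$ tends to zero at the boundary of $g^{-1}(O)$.

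Second, suppose that over some open set $g$ is a homeomorphism that is smooth and nondegenerate on each simplex of a triangulation. Affine interpolation on a suitable subdivision gives a PL homeomorphism. Its values and derivatives are as close to those of $g$ as any positive continuous function prescribes \cite[\S\S8--9]{Mu}, and it agrees with $g$ where $g$ was affine. We always make this replacement, so such mappings count as regular.

Theorem \ref{main} is the case $\Lambda=\Y$ of the following statement.

\begin{theorem}\label{induct}
Let $g$ be cellular of finite energy, and let $\Sigma(g)$ lie in a closed polyhedron $\Lambda\subset\Y$. For a line energy assume $\dim\Lambda\leqslant2$. Then $g$ can be approximated by PL homeomorphisms that are modifications of $g$ over any given neighborhood of $\Lambda$.
\end{theorem}

\subsection*{Boxes and Walls}

Let $k\in\{1,2\}$. Let $Q^+\subset\R^k$ be an open cube and $V\subset\R^{3-k}$ a closed cube. A \emph{flat wall} is a section $\{y_i=t\}$, $i\leqslant k$, of the box $Q^+\times V$.

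\begin{lemma}\label{walls}
Let $h\colon N\to Q^+\times V$ be a PL homeomorphism, and let $W_1,\dots,W_m$ be distinct flat walls. Let $S_j\subset N$ be a properly embedded PL surface homeomorphic to $W_j$ that coincides with $h^{-1}(W_j)$ on $\partial N$ and outside a compact set. Suppose that $S_j$ and $S_l$ are disjoint when $W_j$ and $W_l$ are parallel, and otherwise cross along a single arc. Then there is a homeomorphism $h'\colon N\to Q^+\times V$, equal to $h$ on $\partial N$ and outside a compact set, with $h'(S_j)=W_j$ for all $j$.
\end{lemma}

\begin{proof}
Pass to a closed box outside which the two systems agree. There each $S_j$ is a disk with the standard boundary. The arcs have the standard endpoints, so they cut the disks in the standard pattern. By Alexander's theorem the first family cuts the box into balls, and the second family cuts each of these into balls. Extend $h$ from the boundary over the arcs, then over the pieces of the disks, and then over the balls.
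\end{proof}

\section{Analytical Requisites}

The coordinates of a cellular mapping obey the maximum and minimum principles. A cellular mapping in $\W$ is therefore differentiable almost everywhere \cite{On}. If $p\geqslant3$, it also takes null sets to null sets \cite{MM}. We shall use as well that a continuous $\W$ mapping of a square into $\R^3$ has an image of volume zero, a consequence of Morrey's inequality.

\subsection{Strong Convergence}

Write $|\xi|_1=\sum|\xi_i|$.

\begin{lemma}\label{strong}
Let $g_n\to g$ uniformly, all mappings having finite energy.
\begin{itemize}
\item[(a)] If $\limsup\|Dg_n\|\leqslant\|Dg\|$, then $\|Dg_n-Dg\|\to0$.
\item[(b)] Suppose that almost everywhere in $\X$
\begin{equation}\label{dom}
|Dg_n\,v|_1\leqslant|Dg\,v|_1+\gamma_n|v|\quad\text{for all }v\in\R^3,
\end{equation}
where $\gamma_n\to0$ in $L^p(\X)$. Then $Dg_n\to Dg$ in $L^p$ on the set where the range of $Dg$ is a coordinate subspace (possibly $0$ or $\R^3$).
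\end{itemize}
\end{lemma}

\begin{proof}
In both cases $Dg_n\rightharpoonup Dg$, and (a) follows from uniform convexity. In (b) the functions $|Dg_n|^p$ are equi-integrable, so convergence in measure suffices. Choose a measurable frame $v_1,v_2,v_3$ such that each $Dg\,v_l$ is zero or a coordinate vector. We may restrict to a set on which the frame is bounded. If $Dg\,v_l=0$, then $Dg_nv_l\to0$ by \eqref{dom}. If $Dg\,v_l=e_i$, then $\xi=Dg_nv_l$ satisfies
\[
|\xi-e_i|_1\leqslant2(1-\xi_i)+3\gamma_n|v_l| .
\]
The integral of the right side tends to zero by weak convergence.
\end{proof}

\subsection{Collapsing a Null Set}

Collapses of this kind go back to Alberti, Cs\"ornyei and Preiss \cite{ACP}. G\'asp\'ar \cite[Corollary 1.15]{Ga} maps a compact null set into finitely many hyperplanes by a 1-Lipschitz mapping close to the identity. We need the mapping to be cellular, and our set is not compact. The proof combines Perron's method with the Alexandrov--Bakelman--Pucci argument.

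\begin{lemma}\label{collapse}
Let $K\subset\R^k$ be bounded and open, let $E\subset K$ be a relatively closed null set, and let $0<\eta<\frac1{10}$. Let $r\geqslant0$ be a $\frac14$-Lipschitz function on $\R^k$, positive exactly on $K$. Then there is a gradient $P$ of a convex function on $\R^k$, and a closed polyhedron $\Lambda\subset K$ with $\dim\Lambda<k$, such that
\begin{itemize}
\item $P$ is $(1+2\eta)$-Lipschitz and $|P-\id|\leqslant r$,
\item $P$ is PL on $K$ and regular over $K\setminus\Lambda$,
\item $P(E)\subset\Lambda$.
\end{itemize}
\end{lemma}

\begin{proof}
Divide $K$ into a locally finite family of cubes, each of diameter at most the minimum of $r$ on it. Choose an open set $A$, $E\subset A\subset K$, whose closure in $K$ occupies less than the fraction $(\eta/60)^k$ of each cube. A cube that meets $\overline B(y,\varrho)$, where $\varrho>r(y)$, lies in $B(y,3\varrho)$. Hence
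\begin{equation}\label{density}
|\overline A\cap K\cap\overline B(y,\varrho)|\leqslant(\eta/20)^k|B(y,\varrho)|\qquad\text{for }\varrho>r(y).
\end{equation}
Put $q(y)=|y|^2/2$, and call $F$ \emph{semiconcave} if $F-(1+\eta)q$ is concave.

\step{1}{An extremal function}
Let $A'\subset A$ be open with $A'\Subset K$. Consider the semiconcave functions $F\geqslant q$ with the property
\begin{equation}\label{envelope}
\text{every affine function that is $\leqslant F$ outside $A'$ is $\leqslant F$ everywhere.}
\end{equation}
One such function is $M+\frac{1+\eta}2(|y|-R)_+^2$, for large $R$ and $M$. The class is closed under infima and under convex envelopes. Its least element $\psi$ is therefore convex, and $w=\psi-q\geqslant0$ satisfies $-I\leqslant D^2w\leqslant\eta I$.

If a semiconcave $F\geqslant q$ is $\geqslant\psi$ on $A'$, then $\min(F,\psi)$ is in the class, so $F\geqslant\psi$ everywhere. Taking $F=q+\frac\eta2|\cdot-z|^2$ with distant $z$ shows that $w$ has compact support. Next, suppose that $w-\frac\eta4|\cdot-z|^2$ attains a positive maximum $m$ at $y$. Then $y\in\overline{A'}$. Otherwise the function
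\[
F=q+m-\sigma+\tfrac\eta4|\cdot-z|^2+\tfrac\eta4|\cdot-y|^2,
\]
with small $\sigma>0$, would be $\geqslant\psi$ on $A'$ and $<\psi$ at $y$.

\step{2}{The bound $w\leqslant\eta r^2$}
If the bound fails, let $y_0$ maximize $\sqrt{w/\eta}-r$, and put $s=\sqrt{w(y_0)/\eta}>r(y_0)$. Then $\sqrt{w(y)/\eta}\leqslant s+|y-y_0|/4$ for all $y$. For $z\in B(y_0,s)$ the function $w-\frac\eta4|\cdot-z|^2$ has a positive maximum at some $y\in\overline{A'}$. There $|y-z|\leqslant2\sqrt{w(y)/\eta}$, whence $|y-y_0|\leqslant6s$. Moreover $z=y-\frac2\eta\nabla w(y)$, which is a $(3/\eta)$-Lipschitz function of $y$. Thus
\[
|B(y_0,s)|\leqslant(3/\eta)^k\,|\overline{A'}\cap\overline B(y_0,6s)|,
\]
contrary to \eqref{density}.

Now take $A'=\{y\in A:\dist(y,\partial K)>1/n\}$ and pass to a uniformly convergent subsequence. The limit $\psi$ is convex and semiconcave, and $0\leqslant\psi-q\leqslant\eta r^2$. It satisfies \eqref{envelope} for $A$, because $A\setminus A'$ lies within $1/n$ of the complement of $A$. So every $y$ is a convex combination of points $a_i\notin A$, with $\psi(y)$ equal to the same combination of the values $\psi(a_i)$. At these points $\nabla\psi(a_i)=\nabla\psi(y)$. Since $|\nabla w|^2\leqslant2\eta w\leqslant2\eta^2r^2$, it follows that $|a_i-y|\leqslant r(y)$.

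\step{3}{Discretization}
Choose a continuous $\beta>0$ on $K$ with $\beta\leqslant\eta r^2$, and with $\beta<\frac\eta2\dist(\cdot,\R^k\setminus A)^2$ on $E$. The paraboloids
\[
\Pi_a(y)=\psi(a)+\nabla\psi(a)\cdot(y-a)+(1+2\eta)q(y-a)
\]
satisfy $\eta\,q(\cdot-a)\leqslant\Pi_a-\psi\leqslant|\cdot-a|^2$. Let $a$ range over $\R^k\setminus K$ and over a subset of $K\setminus A$ that is locally finite in $K$. Let $\tilde\psi$ be the convex envelope of $\inf_a\Pi_a$. By Step 2, a sufficiently dense choice of the points $a$ gives $\psi\leqslant\tilde\psi\leqslant\psi+\beta$ on $K$, while $\tilde\psi=q$ outside $K$. The mapping $P=\nabla\tilde\psi$ is $(1+2\eta)$-Lipschitz, and $|P-\id|^2\leqslant4\eta(\tilde\psi-q)\leqslant r^2$.

The Legendre transform of $\tilde\psi$ is $\sup_a\Pi_a^*=q/(1+2\eta)+\varphi$, where $\varphi$ is a supremum of affine functions. Suppose the supremum at $\xi\in K$ is attained by $a$. Then the point $y$ with $\nabla\Pi_a(y)=\xi$ satisfies $\tilde\psi(y)=\Pi_a(y)$ and $P(y)=\xi$. Hence $\eta\,q(y-a)\leqslant\beta(y)$. This shows that $y\notin E$, and that only finitely many $a$ are active on a compact subset of $K$. So $\varphi$ is PL on $K$, and so is $P$. Let $\Lambda$ be the set of corners of $\varphi$ in $K$. For $\xi\in K\setminus\Lambda$ the fiber $P^{-1}(\xi)$ is the single point $y=\xi/(1+2\eta)+\nabla\varphi(\xi)$, which is not in $E$.
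\end{proof}

\subsection{Flattening the Domain}

\begin{lemma}\label{flatten}
Let $U\subset\R^3$ be bounded and open, and let $g\in\W(U,\R^3)$ be continuous. Let $F$ be $g$ or one of its coordinates. Let $j\in\{1,2\}$, $Z=\{\rank DF\leqslant j\}$ and $\eps>0$. There are finitely many disjoint closed cubes $B\subset U$, subordinate to any given open cover, concentric cubes $B'\subset B$, and PL mappings $\Phi_t\colon U\to U$, $0\leqslant t<1$, with the following properties.
\begin{itemize}
\item[(a)] $\Phi_t$ preserves each $B$, is the identity elsewhere, and is a homeomorphism for $t>0$. The $\Phi_t$ are uniformly Lipschitz, and $\Phi_t\to\Phi_0$ as $t\to0$.
\item[(b)] On $B'$, the mapping $\Phi_0$ is the orthogonal projection onto a $j$-dimensional central section $I$. Moreover $g|_I\in\W(I)$ and $g\circ\Phi_0\in\W(U)$.
\item[(c)] The integral of $|DF|^p$ over $(Z\cup\bigcup B)\setminus\bigcup B'$ is less than $\eps^p$.
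\item[(d)] $\|D(F\circ\Phi_t)-DF\|_{L^p}<\eps$ for $t=0$ and for a sequence of $t\to0$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix a small $\sigma>0$ and put $d(x)=(1-|x|_\infty)_+/\sigma$. The model for $\Phi_t$ on $[-1,1]^3$ is the composition, over $l>j$, of the mappings that change only the $l$-th coordinate, by
\[
x_l\mapsto x_l-(1-t)\operatorname{sgn}(x_l)\min\{|x_l|,d(x)\}.
\]
The inner cube is $|x|_\infty\leqslant1-\sigma$.

At an $L^p$-Lebesgue point $x\in Z$ of $DF$, choose the axes so that $L=DF(x)$ annihilates the last $3-j$ of them. Transplant the model to a cube $B$ of half-side $s$ centered at $x+\tau$, where $|\tau|_\infty\leqslant\sigma s$. Since $L\,D\Phi_t=L$, we have
\[
D(F\circ\Phi_t)-L=(DF\circ\Phi_t-L)\,D\Phi_t .
\]
Let $B^*$ be the cube of half-side $(1+\sigma)s$ centered at $x$. By Fubini's theorem, the average over $\tau$ of $\int_B|D(F\circ\Phi_t)-DF|^p$ is at most $C_\sigma\int_{B^*}|DF-L|^p=o(s^3)$, uniformly in $t$. The chain rule and (b) hold for almost every $\tau$.

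By Vitali's theorem, finitely many disjoint cubes $B^*$ cover $Z$ up to arbitrarily small measure. This gives (c) for small $\sigma$. Fatou's lemma then provides translations satisfying (d).
\end{proof}

If $h$ is PL, then $h\circ\Phi_t\to h\circ\Phi_0$ in $\W$ of every simplex of dimension $1$, $2$ or $3$ in $U$. Indeed, composition with a fixed PL mapping is continuous in $\W$, because the derivative of a Sobolev mapping is almost everywhere tangent to the open simplex that contains its value.

\begin{corollary}\label{concentrate}
Let $g\in\W$ be cellular, let $k\in\{2,3\}$, $K=\Y\cap(\R^k\times\{0\})$ and $\eps>0$. Then $g$ can be approximated by mappings $\tilde g=g\circ\Phi$, with $\Phi$ a compactly supported PL homeomorphism, for which there is a compact $Y_0\subset\Y$ such that
\[
\mathcal H^k(K\cap Y_0)<\eps,\qquad\int_{\{\rank D\tilde g<k\}\setminus\tilde g^{-1}(Y_0)}|D\tilde g|^p<\eps .
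\]
\end{corollary}

\begin{proof}
Apply Lemma \ref{flatten} with $F=g$ and $j=k-1$. The compact set $g(\bigcup I)$ has $\mathcal H^k$-measure zero. Let $Y_0$ be a small closed neighborhood of it. Take $\Phi=\Phi_t$ as in (d), with $t>0$ so small that $\tilde g(\bigcup B')\subset Y_0$.
\end{proof}

\subsection{Extensions with Simple Level Sets}

Below, $d$ denotes the tangential derivative.

\begin{lemma}\label{cone}
Let $\Delta$ be a triangle or a tetrahedron of diameter $s$. Let $v$ be a PL function, defined on $\Delta$ in the first case and on $\partial\Delta$ in the second. Then $v|_{\partial\Delta}$ has a PL extension $w$ to $\Delta$, with values in $v(\partial\Delta)$, such that
\[
\int_\Delta|dw|^p\leqslant C\,s\int_{\partial\Delta}|dv|^p ,
\]
where $C$ also depends on the shape of $\Delta$. For all but finitely many $t$ the level set $\{w=t\}$ is as follows. In a triangle, it consists of arcs joining the same pairs of boundary points as the arcs of $\{v=t\}$. In a tetrahedron, it consists of disjoint disks, one spanning each circle of $\{v=t\}$.
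\end{lemma}

\begin{proof}
Collapse each component of each level set of $v$ to a point. The domain of $v$ is simply connected, so the quotient is a finite tree. Let $\varpi$ be the quotient mapping, and write $v=\bar v\circ\varpi$. Give the tree the length metric for which $\bar v$ is isometric on edges. Choose a root $o$ in the subtree $T=\varpi(\partial\Delta)$, and let $L$ be the largest distance from $o$ in $T$. Morrey's inequality, applied to $\dist(\varpi(\cdot),o)$, gives
\[
L^p\leqslant Cs^{p-\dim\partial\Delta}\int_{\partial\Delta}|dv|^p .
\]

Let $m_\sigma\colon T\to T$ move each point toward $o$ by the distance $\sigma$, stopping at $o$. On a standard PL collar $\partial\Delta\times[0,1]$ put $w(x,\sigma)=\bar v(m_{\sigma L}\varpi(x))$, and on the rest of $\Delta$ put $w=\bar v(o)$. Then $|dw|\leqslant C(|dv|(x)+L/s)$, which gives the estimate.

For generic $t$, consider a point $\zeta\in T$ with $\bar v(\zeta)=t$. It contributes to $\{w=t\}$ the graph of $\sigma=\dist(\varpi(x),\zeta)/L$ over the set of those $x\in\partial\Delta$ for which $\varpi(x)$ lies beyond $\zeta$, as seen from $o$. This set is an arc, respectively a disk, with boundary $\varpi^{-1}(\zeta)\cap\partial\Delta$.
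\end{proof}

\section{Approximation inside a given box}\label{Box}

In this section $k\in\{1,2\}$, and $g$ is cellular of finite energy with
\[
\Sigma(g)\subset K=\Y\cap(\R^k\times\{0\}).
\]
We write points as $(y,z)\in\R^k\times\R^{3-k}$, and accordingly $g=(g_H,g_V)$. Let $Q=[0,\ell]^k$, and let $Q_\rho$ be the closed $\rho$-neighborhood of $Q\times\{0\}$ in the maximum norm. Assume $Q_{3\rho}\subset\Y$, and put
\[
Q^+=(-\rho,\ell+\rho)^k,\qquad V=[-\rho,\rho]^{3-k},\qquad N=g^{-1}(Q^+\times V).
\]
Then $N$ is a PL manifold with boundary $\partial N=g^{-1}(Q^+\times\partial V)$.

Call a homeomorphism $h\colon N\to Q^+\times V$ \emph{admissible} if $h=g$ on $\partial N$ and $h-g\to0$ as $g_H\to\partial Q^+$. Extended by $g$, it is a cellular mapping of $\X$. Lemma \ref{relative}, applied over $Q^+\times(-2\rho,2\rho)^{3-k}$, gives admissible PL homeomorphisms arbitrarily close to $g$.

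Let $\pi\colon\R^k\to Q$ be the nearest point projection. If $k=1$, we also allow $\pi$ to be any nondecreasing 2-Lipschitz PL function that agrees with this projection outside $(0,\ell)$ and differs from it by at most $\rho$.

\begin{definition}
A \emph{straightening} is a continuous mapping $u\colon N\to Q$ of finite energy such that, for some $\pi$ as above:
\begin{itemize}
\item[(S1)] $u=\pi\circ g_H$ on $\partial N$, and $u-\pi\circ g_H\to0$ as $g_H\to\partial Q^+$;
\item[(S2)] $u$ is a uniform limit of mappings $\pi\circ h_H$ with $h$ admissible;
\item[(S3)] outside a closed null set $\Gamma$, $\partial Q\subset\Gamma\subset Q$, the mapping $u$ is a locally trivial PL bundle with fiber $V$.
\end{itemize}
\end{definition}

\begin{lemma}\label{assembly}
Let $u$ be a straightening and $\eps>0$. There is a modification $\tilde g$ of $g$ over the interior of $Q_{3\rho}$ such that $\Sigma(\tilde g)\subset K$ and $\mathcal H^k(\Sigma(\tilde g)\cap Q)<\eps$. Up to an error of $L^p$-norm less than $\eps$, we have $D\tilde g=(Du,0)$ on $N$ and $|D\tilde g|\leqslant C|Dg|$ elsewhere.
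\end{lemma}

\begin{proof}
Let $d$ be the distance to $Q\times\{0\}$ in the maximum norm. Put
\[
\beta=\min\{1,(d/\rho-1)_+\},\qquad \mathbf P(y,z)=(1-\beta)(\pi(y),0)+\beta\,(y,z).
\]
The mapping $\mathbf P$ is cellular and $C$-Lipschitz, and it is the identity outside $Q_{2\rho}$. It takes the complement of $Q_\rho$ onto the complement of $Q\times\{0\}$ by a nondegenerate piecewise smooth homeomorphism. Define $g^\flat=(u,0)$ on $N$ and $g^\flat=\mathbf P\circ g$ elsewhere. By (S1) this mapping is continuous and has finite energy. By (S2) it is a uniform limit of mappings $\mathbf P\circ h$, so it is cellular. Its singular set lies in $K$.

Choose finitely many disjoint closed cubes $\theta\subset Q\setminus\Gamma$ that fill $Q$ up to measure less than $\eps$. Over each of them there is a PL trivialization $(u,\zeta)\colon u^{-1}(\theta)\to\theta\times V$ with $\zeta=g_V$ on $\partial N$. This is clear if $V$ is an interval. If $V$ is a square, it follows by extending an isotopy of $\partial V$ over $V$. Outside $N$ put $\zeta=(1-\beta\circ g)\,g_V$. Let $\kappa$ be a smooth function, $0\leqslant\kappa<1$, that is positive exactly in the interiors of the cubes $\theta$. Define
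\[
\tilde g=g^\flat+\bigl(0,\ t\,\kappa(g^\flat_H)\,\zeta\bigr),\qquad0<t<1 .
\]
Fix $y$ with $\kappa(y)>0$. Then $\tilde g$ maps $u^{-1}(y)$ homeomorphically onto $\{y\}\times t\kappa(y)V$. It maps the rest of $\{g^\flat_H=y\}$ homeomorphically onto the rest of the slice over $y$, because $z\mapsto(\beta+t\kappa(y)(1-\beta))z$ is radially increasing. Over the points with $\kappa(y)=0$, the fibers are those of $g^\flat$. So $\tilde g$ is cellular, and it is regular outside $K\cap\{\kappa=0\}$. Finally $\|D\tilde g-Dg^\flat\|\to0$ as $t\to0$.
\end{proof}

\subsection{Line Energies}

\begin{proposition}\label{Kneser}
Let $k=1$, and consider a line energy. For every $\eps>0$ there is a straightening with $\|Du\|\leqslant(1+\eps)\|Dg\|$, both norms being taken over $\G\cap N$.
\end{proposition}

\begin{proof}
Triangulate $N$ so that $\G\cap N$ lies in the 1-skeleton, $\omega$ is constant on edges, and $g$ is affine on the simplices of $\partial N$. Let $n_0$ be the number of tetrahedra that meet the compact set $\{-\rho/2\leqslant g_H\leqslant\ell+\rho/2\}$. This number is fixed before the next choices.

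Let $\lambda>0$ be small, and take an admissible PL homeomorphism $h$ with $|h-g|<\lambda^2$. Let $t_0<\dots<t_m$ be the points in $(0,\ell)$ of a generic arithmetic progression of step $\lambda$. The disks $S_i=h^{-1}(\{t_i\}\times V)$ are transverse to the triangulation. Each $\partial S_i$ meets every boundary edge at most once, since $g_H$ is affine there.

Put these disks in normal position \cite{Kn}, \cite[Chapter 3]{Ma}. That is, compress them inside tetrahedra and along circles in faces, discard the spheres that split off, and push a disk across an edge whenever one of its pieces in a tetrahedron meets that edge twice. The last move never concerns a boundary edge. No move changes $\partial S_i$ or creates an intersection with an edge. We obtain disjoint normal disks $S_i'$ with $\partial S_i'=\partial S_i$ and
\begin{equation}\label{points}
|g_H-t_i|<\lambda^2\quad\text{at every point where $S_i'$ meets an edge.}
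\end{equation}
In particular, the disks meet at most $n_0$ tetrahedra.

Normal disks cut a tetrahedron into pieces, all but at most six of which are products between two parallel triangles or quadrilaterals. Let $R_i$ be the ball between $S_i'$ and $S_{i+1}'$. Call it \emph{good} if it contains none of the exceptional pieces. At most $6n_0$ of these balls are not good.

A good $R_i$ is a union of product pieces. It is therefore an interval bundle, and the endpoints of its fibers form $S_i'\cup S_{i+1}'$. This set has two components, so the bundle is trivial and every fiber runs from $S_i'$ to $S_{i+1}'$. The edges of the triangulation meet $R_i$ in fibers $J$. Thus there is a PL disk bundle $\tau\colon R_i\to[t_i,t_{i+1}]$ that is affine on each $J$ and equals $g_H$ on $\partial N$.

Let $\pi$ increase from $0$ to $\ell$ with constant slope on the good intervals $[t_i,t_{i+1}]$, and let it be locally constant elsewhere. The slope is $1+O(n_0\lambda)$, so $\pi$ is allowed when $\lambda$ is small. Put $u=\pi\circ\tau$ on the good balls, and extend $u$ as a locally constant function on the rest of $N$. Conditions (S1) and (S3) are clear. Condition (S2) follows from Lemma \ref{walls}, applied to finitely many level disks of $u$.

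By \eqref{points}, the values of $g_H$ at the ends of $J$ differ by at least $\lambda-2\lambda^2$. Jensen's inequality gives
\[
\int_J|Du|^p\leqslant(1+O(n_0\lambda))\int_J|Dg|^p .
\]
On the remaining parts of the edges $Du=0$. Sum over $J$ and take $\lambda$ small.
\end{proof}

\subsection{The Volume Energy}

\begin{proposition}\label{surgery}
Assume Theorem \ref{induct} for line energies. Let $k\in\{1,2\}$ and $g\in\W$. For every $\eps>0$ there are a straightening $u$ and a PL mapping $w\colon N\to\R^k$ such that
\[
\|Dw-Dg_H\|_{L^p(N)}\leqslant C\eps,\qquad|Du\,v|_1\leqslant|Dw\,v|_1\quad\text{a.e., for all }v\in\R^3 .
\]
\end{proposition}

\begin{proof}
Here $\pi$ is the nearest point projection. Put $\delta=c\min\{\rho,\dist(g_H,\partial Q^+)\}$ on $N$, where $c$ is a small absolute constant.

\step{1}{Control on a grid}
Fix $i\leqslant k$. Apply Lemma \ref{flatten} in $U=N\setminus\partial N$ to $F=g_i$, with $j=1$, so that $Z=U$. Take the cubes so small that $|g\circ\Phi_t-g|<\delta$. Put $G=g\circ\Phi_0$. The integral of $|\nabla G_i|^p$ outside $\bigcup B'$ is at most $C\eps^p$. Choose $\rho'<\rho$ so that the cubes, for all $i$, lie in $\{|g_V|_\infty<\rho'\}$. Put $\Omega=\{x\in N:|g_V|_\infty>\rho'\}$.

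Take a fine Whitney triangulation of $U$, with uniformly nondegenerate tetrahedra. Call a tetrahedron \emph{free} if it lies neither in $\Omega$ nor in a cube $B'$. We require that $G$ oscillate by less than $\min\{\delta,(\rho-\rho')/2\}$ on each tetrahedron, so that the free ones stay away from $\partial N$. We also require that the stars of the free tetrahedra carry energy at most $C\eps^p$ of $G_i$.

Move the vertices independently at random, by a small fraction of the local size. Fubini's theorem gives a position in which $G$ is of class $\W$ on all edges and faces, and
\begin{equation}\label{grid}
\sum_{\Delta\ \mathrm{free}}\Bigl(s_\Delta^2\int_{\Delta^{(1)}}|dG_i|^p+s_\Delta\int_{\Delta^{(2)}}|dG_i|^p\Bigr)\leqslant C\eps^p .
\end{equation}
Here $s_\Delta$ is the diameter and $\Delta^{(l)}$ is the $l$-skeleton. We may also assume that the corresponding sum for all of $G$ is finite.

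Let $\G$ be the union, over $i\leqslant k$, of the segments $I$ and of the $\Phi_0$-images of the edges of free tetrahedra. Give an edge of $\Delta$ that misses the cubes $B$ the weight $s_\Delta^2$, and give the finitely many other segments the weight $1$. Then $g$ has finite line energy. Apply Theorem \ref{induct} over $Q^+\times(-2\rho,2\rho)^{3-k}$. We obtain an admissible PL homeomorphism $h$, with $h=g$ on $\Omega$ and $|h-g|<\delta$, that is as close to $g$ in this line energy as we please.

For each $i$, the $i$-th coordinate of $h\circ\Phi_0$ is then close to $G_i$ on the edges of the free tetrahedra. It equals $G_i$ on $\Omega$. On a cube $B'$, the two functions differ by $h_i-g_i$ composed with the projection onto $I$. So they are close in $\W$ on $B'$ and on the finitely many faces in $B'$. All of this persists for
\[
h^i=h\circ\Phi_t,\qquad v_i=\text{the $i$-th coordinate of }h^i ,
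\]
when $t>0$ is small. The mapping $h^i$ is a PL homeomorphism, equal to $h$ outside a compact subset of $U$, and $|h^i-g|\leqslant C\delta$.

\step{2}{The mapping $w$}
Put $w_i=v_i$ on all edges and on the tetrahedra that are not free. Extend $w_i$ by Lemma \ref{cone}, first over the remaining faces and then over the free tetrahedra. By \eqref{grid} and Step 1, the free tetrahedra carry energy at most $C\eps^p$ of $w_i$. The same is true of $g_i$, by Lemma \ref{flatten}(c),(d). On the other tetrahedra $w_i=v_i$ is close to $G_i$, and hence to $g_i$. Thus $w=(w_1,\dots,w_k)$ satisfies the first assertion. Moreover $|w-g_H|\leqslant C\delta$, and $w=g_H$ near $\partial N$.

Let $w^n$ be defined in the same way, but operating only on the first $n$ free tetrahedra and on the faces between two of them. Then $|w^n-g_H|\leqslant C\delta$, and $w^n_i=v_i$ outside a compact set. On any given compact set, $w^n=w$ for large $n$.

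\step{3}{Level surfaces}
Let $t\in(0,\ell)$ be generic, and put $S=\{v_i=t\}$ and $S'=\{w_i^n=t\}$. The homeomorphism $h^i$ takes $S$ onto a flat wall $W$. We claim that $S'$ consists of closed surfaces and one further component $S^*$. This component coincides with $S$ near $\partial N$ and outside a compact set, and there is a homeomorphism
\begin{equation}\label{param}
\iota\colon W\to S^*\quad\text{with}\quad|g\circ\iota-\id|\leqslant C\,\delta\circ\iota .
\end{equation}

Consider the part of $S$ in the untouched simplices, together with the arcs of $S$ in the operated faces. Let $R$ be a thin regular neighborhood of this set in $S$. By Lemma \ref{cone}, the surface $S'$ is obtained from $R$ by capping every new boundary circle with a disk. This identification preserves each simplex.

There are finitely many such circles, and each lies in one tetrahedron. Its image under $h^i$ has diameter at most $C\delta$, so it bounds a disk of diameter at most $C\delta$ in the convex set $W$. Remove the outermost of these disks from $S$. What remains is the component of $R$ that contains $\partial S$ and the noncompact part of $S$. Capping it replaces small disks by small disks, and gives $S^*$ with \eqref{param}. The other components of $R$ give closed surfaces. This proves the claim. We call $S^*$ an \emph{old wall}.

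\step{4}{Exchange of disks}
Put $\lambda=\ell/n$. For each $i$, take the old walls at the levels in $(0,\ell)$ of a generic progression of step $\lambda$. If $k=1$, these are also the \emph{new walls}.

Let $k=2$. The fiber of $w^n$ over a pair of levels is a compact 1-manifold with exactly two boundary points, since $w^n=g_H$ on $\partial N$. So two old walls from different families cross along one arc and finitely many circles. By \eqref{param}, each circle bounds a disk in either wall, and these disks lie in the interior of
\[
N_1=\{x\in N:\dist(g_H(x),Q)\leqslant\rho/2\}.
\]
The curves on any one wall are disjoint, so the disks miss the arcs.

Cut all the old walls along all the circles. Each wall has one \emph{root} piece, which contains its boundary and its arcs. Every other piece is a disk with holes and has one outer circle. Along each circle four pieces meet, an inner and an outer one from each of two walls. Glue the outer piece of each wall to the inner piece of the other, and push the two resulting sheets apart in a thin tube around the circle.

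Every piece that is not a root is now attached along its outer circle to exactly one parent. Hence the descendants of a root form a finite tree and include no other root. By induction from the leaves, they fill the holes of the root with disks. We call the resulting surface a \emph{new wall}, give it the level of its root, and discard the components without a root. The new walls meet only along the arcs. They agree with the old ones near $\partial N$ and outside $N_1$.

In both cases, Lemma \ref{walls} gives an admissible homeomorphism $h_n$ that takes the new walls onto the flat walls with the same levels.

\step{5}{Passage to the limit}
Put $u_n=\pi\circ(h_n)_H$. Up to an error $C\lambda$, the $i$-th coordinate of $u_n(x)$ is $\lambda$ times the number of new walls of the $i$-th family that lie below $x$. Outside the thin tubes, the new walls are contained in the union of the old ones. Inside a tube there are at most two sheets. So a generic path that crosses the old walls $m$ times changes $u_n$ by at most $(m+C)\lambda$ in the norm $|\cdot|_1$.

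Triangulate $N$ so that $w$ is affine on each simplex. For $x,x'$ in one simplex and $n$ large, we obtain
\begin{equation}\label{lip}
|u_n(x)-u_n(x')|_1\leqslant|w(x)-w(x')|_1+C\lambda .
\end{equation}

Next let $x\notin N_1$. The set $g^{-1}(\{g_H(x)\}\times V)$ is connected, misses $N_1$ and meets $\partial N$. It misses every new wall of the $i$-th family whose level differs from $g_i(x)$ by more than $C\delta(x)$. Therefore
\begin{equation}\label{edge}
|u_n-\pi\circ g_H|\leqslant C\delta+C\lambda\quad\text{on }N\setminus N_1 .
\end{equation}
By \eqref{lip} and \eqref{edge}, a subsequence of $u_n$ converges uniformly on $N$. Its limit $u$ satisfies (S1), (S2) and $|Du\,v|_1\leqslant|Dw\,v|_1$.

It remains to check (S3). Make $w$ simplicial on the compact polyhedron $w^{-1}(Q)$, and let $\Gamma$ be the $(k-1)$-skeleton of the triangulation of $Q$. Over $Q\setminus\Gamma$ the mapping $w$ is a PL bundle. Each fiber has one component that meets $\partial N$. It is an arc if $k=2$, and a disk, by Step 3, if $k=1$. These components form an open set $T\subset N$.

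A generic one of these components misses the old walls and joins each of its points to $\partial N$. Hence $|u_n-w|\leqslant C\lambda$ on it, and so $u=w$ on $T$. For $y\in Q\setminus\Gamma$ the fiber $u^{-1}(y)$ is compact by (S1) and connected by (S2). Its intersection with $T$ is nonempty, compact and relatively open, so it is the whole fiber. Thus $u$ restricted over $Q\setminus\Gamma$ is the bundle $w|_T$.
\end{proof}

\section{Approximation inside a given ball}

The first lemma is Sullivan's hyperbolic version \cite{Su} of Kirby's torus trick. It involves no inverse of the given mapping, so it applies to limits of embeddings. Write $B_r=B(0,r)$.

\begin{lemma}\label{wrap}
There is $\theta\in(0,1)$ such that for each $\eps>0$ there are $R>2$, $\sigma>0$ and $C_\eps$ with the following property. Let $F\in\W(B_R,\R^3)$ be a uniform limit of embeddings $F_n$, with $|F-\id|<\sigma$. Then there is $\tilde F\in\W(B_R,\R^3)$, a uniform limit of embeddings that agree with $F_n$ outside $B_1$, such that $\tilde F=\id$ on $B_\theta$, $|\tilde F-\id|<\eps$, and
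\[
\|D\tilde F-I\|_{L^p(B_1)}\leqslant\eps+C_\eps\|DF-I\|_{L^p(B_R)} .
\]
\end{lemma}

\begin{proof}
Fix a closed orientable hyperbolic 3-manifold $M$. Represent its universal cover as $\widehat\R^3\setminus\overline B_\theta$. For small $\theta$, the ball $b=\widehat\R^3\setminus B_{1/2}$ has small hyperbolic radius, so it embeds in $M$. Choose $m\in M\setminus b$.

The manifold $M\setminus\{m\}$ immerses in $\R^3$ \cite{Wh}. Restricting to the complement of a closed ball about $m$, we may take the immersion to be finite-to-one. Compose it with a M\"obius transformation and, by the disk theorem, with a diffeomorphism of $M\setminus\{m\}$. This gives a finite-to-one immersion $\iota\colon M\setminus\{m\}\to\widehat\R^3$ that is the identity on $b$. Let $S$ be the finite set $\{m\}\cup\iota^{-1}(\infty)$.

For small $\rho$, let $M_\rho$ be $M$ without the open $\rho$-balls about $S$. Choose $R$ with $\iota(M_{\rho/2})\subset B_{R-1}$. If $\sigma$ is small, the equation $\iota\circ\hat F=F\circ\iota$ defines a mapping $\hat F\colon M_\rho\to M$ close to the inclusion. Let $c\colon M\to M$ be a 3-Lipschitz radial mapping that collapses the $2\rho$-balls about $S$ to their centers and is the identity outside the $4\rho$-balls. Then $G=c\circ\hat F$ extends over the $\rho$-balls by constants.

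The mappings $\hat F_n$ defined in the same way are embeddings. By the Schoenflies theorem \cite{Br} they extend to homeomorphisms of $M$ that take the $\rho$-balls into the $2\rho$-balls. Approximating $c$ by radial homeomorphisms, we see that $G$ is a uniform limit of homeomorphisms $G_n$.

Lift $G$ to a mapping $\tilde G$ of the universal cover at hyperbolic distance $O(\rho)$ from the identity. It agrees with $F$ near $\partial B_1$. Define $\tilde F=F$ outside $B_1$, $\tilde F=\tilde G$ on $B_1\setminus\overline B_\theta$, and $\tilde F=\id$ on $\overline B_\theta$. The same formula, applied to $F_n$ and $G_n$, gives the required embeddings.

In a fixed finite atlas of $M$ we have
\[
\|DG-I\|_{L^p}\leqslant C\rho^{3/p}+C_\rho\bigl(\sigma+\|DF-I\|_{L^p(B_R)}\bigr).
\]
On the Whitney balls of $B_1\setminus\overline B_\theta$, taken relative to the sphere $\partial B_\theta$, the covering projection has uniformly bounded distortion in $C^2$ after rescaling. So the $L^p$-mean of $D\tilde G-I$ over each of these balls obeys the same bound, with an extra term $C\rho$. Sum over the balls, and choose first $\rho$ and then $\sigma$. Since $\tilde G-\id$ tends to zero at $\partial B_\theta$, we have $\tilde F\in\W$.
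\end{proof}

Let $g\in\W$ be cellular, and put $\mu(A)=\int_{g^{-1}(A)}|Dg|^p$. Call $y\in\Y$ a \emph{full point} if $y=g(x)$, where $x$ is a point of differentiability of $g$, an $L^p$-Lebesgue point of $Dg$, and $\det Dg(x)\ne0$. If $p\geqslant3$, almost every point of $\Y$ is full, by the area formula and the preservation of null sets.

\begin{proposition}\label{ball}
Let $B=B(y,r)\Subset\Y$. In each of the following cases there is a modification $\tilde g$ of $g$ over $B$ that is regular over a ball of radius $\theta r/2$ in $B$.
\begin{itemize}
\item[(a)] The point $y$ is full and $r$ is small. Here $\|D\tilde g-Dg\|^p=o(r^3)$ as $r\to0$.
\item[(b)] The exponent satisfies $p<3$. Here $\|D\tilde g-Dg\|^p\leqslant C\mu(B)+\eps$, for any given $\eps>0$.
\end{itemize}
\end{proposition}

\begin{proof}
(a) Put $s=r/2$ and $L=Dg(x)$. The mappings $F(\xi)=(g(x+sL^{-1}\xi)-y)/s$ tend to the identity uniformly and in $\W$ on every ball. Replace $F$ by $\tilde F$ from Lemma \ref{wrap}. The new mapping is cellular by Lemma \ref{limits}. It maps an ellipsoid affinely onto $B(y,\theta s)$. Its fibers are connected, so it is regular over that ball.

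(b) Since $p<3$, a set of points $a\in B(y,r/4)$ of positive measure satisfies
\[
\int_B|\xi-a|^{-p}\,d\mu(\xi)\leqslant Cr^{-p}\mu(B).
\]
For almost every $a$ the fiber $g^{-1}(a)$ is a single point $x_0$. Indeed, a nondegenerate fiber meets one of a countable dense family of coordinate planes on which $g$ is of class $\W$, and these have null images. Fix $a$ with both properties.

Let $\Theta$ project $B(a,r/2)\setminus\{a\}$ radially onto its boundary, and let it be the identity elsewhere. The energy of $\Theta\circ g$ on $g^{-1}(B)$ is at most $C\mu(B)$. Choose a small ball $b=B(x_0,s)$ with $g(\overline b)\subset B(a,r/2)$, such that $\Theta\circ g\in\W(\partial b)$ and $s\int_{\partial b}|d(\Theta\circ g)|^p$ is small. Then choose a small $\rho$ with $g^{-1}(\overline B(a,2\rho))\subset b$.

Let $h$ be a PL homeomorphism very close to $g$. On $B(a,R\rho)$ the mapping $g\circ h^{-1}$ is of class $\W$ and uniformly close to the identity. Apply Lemma \ref{wrap} to it at scale $\rho$, and compose with $h$ again. This gives a modification $g_1\in\W$ of $g$ over $B(a,2\rho)$ that is regular over $B(a,\theta\rho)$. Its energy is finite but uncontrolled.

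Let $\Theta_1$ dilate $B(a,\theta\rho)$ onto $B(a,r/2)$ and equal $\Theta$ elsewhere. Then $g_2=\Theta_1\circ g_1$ is cellular, is regular over $B(a,r/2)$, and equals $\Theta\circ g$ outside a compact subset of $b$. Finally, let $\Psi$ dilate $B(x_0,\tau s)$ onto $b$, project the rest of $b$ radially onto $\partial b$, and be the identity outside $b$. The cellular mapping $\tilde g=g_2\circ\Psi$ is regular over $B(a,r/2)$, and
\[
\int_b|D\tilde g|^p\leqslant\tau^{3-p}\int_b|Dg_2|^p+Cs\int_{\partial b}|d(\Theta\circ g)|^p .
\]
Take $\tau$ small.
\end{proof}

\section{Completing the proof of Theorem \ref{main}}

We prove Theorem \ref{induct} by induction on $k=\dim\Lambda$. The argument is run twice, first for line energies and then for the volume energy. Proposition \ref{surgery} is used only in the second run, so there is no circularity. All modifications are made over the given neighborhood of $\Lambda$.

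\step{1}{The case $k=0$}
Treat the points of $\Lambda$ separately, with summable errors. Let $B$ be a small closed cube centered at one of them, $y$. The set $g^{-1}(B)$ is bounded by a PL sphere, so it is a PL ball. Replace $g$ on it by a PL homeomorphism $h$ onto $B$ with the same boundary values. Then compose with a radial homeomorphism that shrinks $B$ by a factor $t$, is the identity outside $2B$, and is $C$-Lipschitz. The $p$-th power of the error is at most $C$ times the energy of $g$ over $2B$, plus $Ct^p$ times the energy of $h$. The first term is small when $B$ is small, because $Dg=0$ almost everywhere on $g^{-1}(y)$. The second is small when $t$ is small.

\step{2}{Reduction to a flat singular set}
Let $k\in\{1,2\}$. By induction it suffices to make $g$ regular over the complement of the $(k-1)$-skeleton of $\Lambda$. In that complement the open $k$-simplices have a locally finite family of disjoint neighborhoods. We work in one of them at a time, with modifications over a smaller neighborhood of the simplex. After a rigid motion we may thus assume
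\[
\Sigma(g)\subset K=\Y\cap(\R^k\times\{0\}).
\]
For $k=3$ this holds with $K=\Y$. Below, $|\cdot|$ denotes $k$-dimensional measure in $K$. Our next aim is to make the singular set a null subset of $K$.

For a line energy and $k=2$ this is immediate. The set $g(\G)$ is closed in $\Y$ and has area zero. Apply Lemma \ref{relative} over $\Y\setminus g(\G)$, using a neighborhood of $K\setminus g(\G)$ on which $\dist(\cdot,K)<\dist(\cdot,g(\G))$. The mapping is unchanged on $\G$, and its singular set now lies in $K\cap g(\G)$. In this case we go directly to Step 5.

\step{3}{Removing a definite fraction}
In the remaining cases we claim that $g$ can be approximated by modifications $\tilde g$ over relatively compact subsets of $\Y$ with
\begin{equation}\label{fraction}
\Sigma(\tilde g)\subset K,\qquad|\Sigma(\tilde g)|\leqslant(1-c)|K| ,
\end{equation}
where $c>0$ is absolute. For $k\in\{2,3\}$, first apply Corollary \ref{concentrate}; this does not change $\Sigma(g)$. We may thus assume that $|K\cap Y_0|<|K|/4$, and that the points outside $g^{-1}(Y_0)$ where $\rank Dg<k$ carry energy less than $\eps$. For $k=1$ put $Y_0=\emptyset$.

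\smallskip
\emph{The cases $k=1,2$.} Fix a compact subset of $K\setminus Y_0$ whose interior in $K$ has measure greater than $|K|/2$. In it choose finitely many disjoint closed cubes $Q$, with sides parallel to the axes and shorter than $1/n$, and with total measure greater than $|K|/2$. We may assume that the sets $g^{-1}(\partial Q\times\{0\})$ carry no energy. Choose $\rho<1/n$ so that the sets $Q_{3\rho}$ are disjoint and miss $Y_0$, and so that the total energy over the sets $Q_{3\rho}\setminus(Q\times\{0\})$ is less than $1/n$.

In each box apply Proposition \ref{Kneser} or \ref{surgery}, and then Lemma \ref{assembly}, with errors that tend to zero in total. The resulting mappings $g_n$ satisfy \eqref{fraction} with $c=1/4$, and $g_n\to g$ uniformly.

For a line energy, $\limsup\|Dg_n\|\leqslant\|Dg\|$, and Lemma \ref{strong}(a) proves the claim.

For the volume energy, the mappings $g_n$ satisfy \eqref{dom}. Outside $g^{-1}(K)$ the range of $Dg$ is $\R^3$. On $g^{-1}(K)$ it lies in $\R^k\times\{0\}$ almost everywhere. By Lemma \ref{strong}(b), $Dg_n\to Dg$ in $L^p$, except possibly on the set where $k=2$ and $\rank Dg=1$. On the part of this set inside $g^{-1}(Y_0)$ we have $Dg_n=Dg$. The other part carries energy less than $\eps$, and \eqref{dom} applies there. Hence $\limsup\|Dg_n-Dg\|^p\leqslant C\eps$.

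\smallskip
\emph{The case $k=3$.} Let $Y_1$ be the set of points of $\Y\setminus Y_0$ that are not full. If $p\geqslant3$, then $|Y_1|=0$. If $p<3$, then $\mu(Y_1)<\eps$, and we choose an open set $O\supset Y_1$ with $\mu(O)<\eps$.

Consider two kinds of small balls: those centered at full points for which the error in Proposition \ref{ball}(a) is less than $\eps r^3$ and, if $p<3$, those contained in $O$. By Vitali's theorem, finitely many disjoint balls of these kinds cover half of the measure of $\Y$. Apply Proposition \ref{ball} in each. The $p$-th power of the total error is at most $C\eps(1+|\Y|)$, and \eqref{fraction} holds with $c=\theta^3/16$.

\step{4}{A null singular set}
Apply Step 3 over a neighborhood $O_1$ of $K$, then over a neighborhood $O_2$ of the new singular set, and so on, with summable errors. By \eqref{fraction} we can arrange that $O_j$ lies within $1/j$ of $K$, and that
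\[
\overline O_{j+1}\cap\Y\subset O_j,\qquad|O_{j+1}\cap K|\leqslant(1-c/2)|O_j\cap K| .
\]
The limit has finite energy, and it is cellular by Lemma \ref{limits}. It is regular outside every $\overline O_j$. We may therefore assume that $E=\Sigma(g)$ is a closed null subset of $K$.

\step{5}{Lowering the dimension}
Take $P$ and $\Lambda$ from Lemma \ref{collapse}, and call the latter $\Lambda'$. If $k=3$, put $\mathbf P=P$.

If $k<3$, choose a smooth $\varrho>0$ on $K$, with $|\nabla\varrho|\leqslant1$, such that $\{|z|\leqslant\varrho(y)\}$ lies in the given neighborhood of $K$. Choose a smooth nonincreasing $\chi\geqslant0$ with $\chi(0)=1$, $\chi'(0)<0$ and $\chi=0$ on $[1,\infty)$. For $y\in K$ put
\[
\mathbf P(y,z)=\bigl(y+\chi(|z|^2/\varrho(y)^2)\,(P(y)-y),\ z\bigr),
\]
and let $\mathbf P$ be the identity elsewhere. Since $s|\chi'(s)|\leqslant C(1-\chi(s))$, the derivative of the first component with respect to $y$ is
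\[
(1-\chi)I+\chi\,DP+O\bigl((1-\chi)\,r/\varrho\bigr).
\]
If $r\leqslant\eta\varrho$ and $\eta$ is small, this matrix is positive definite for $z\ne0$. So $\mathbf P$ is a homeomorphism on each slice with $z\ne0$, and its Lipschitz constant is at most $1+C\eta$.

In all cases $\mathbf P$ is cellular and regular outside $\Lambda'$, and $\mathbf P(E)\subset\Lambda'$. Hence $\Sigma(\mathbf P\circ g)\subset\Lambda'$. By Lemma \ref{strong}(a), the mappings $\mathbf P\circ g$ approximate $g$ as $\eta$ and $r$ tend to zero. Since $\dim\Lambda'<k$, the induction hypothesis completes the proof of Theorem \ref{induct}.

\smallskip
To obtain Theorem \ref{main}, take $\Lambda=\Y$, $\eps=1/j$ and $\delta=\min\{1,\dist(\cdot,\partial\Y)\}/j$. Condition (iv) holds because $f$ is proper. The converse implication is Lemma \ref{limits}. \qed

\section{Applications to Elastic Bodies and Closed Manifolds}\label{Appl}

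\subsection{Prescribed boundary values}

\begin{proof}[Proof of Theorem \ref{bdry}]
Let $T_t$ and $S_t$ be the flows of smooth vector fields that point transversally into $\X$ and $\Y$ along their boundaries. For small $|t|$, the mapping $(x,t)\mapsto T_t(x)$, $x\in\partial\X$, is a bi-Lipschitz collar, and the same holds for $S_t$. For small $\eta>0$ define
\[
f_\eta=S_\eta\circ f\circ T_\eta^{-1}\ \text{ on }T_\eta(\overline\X),\qquad f_\eta(T_t(x))=S_t(f(x))\ \text{ for }x\in\partial\X,\ 0\leqslant t\leqslant\eta .
\]
The same formulas turn homeomorphisms into homeomorphisms, and $f_\eta(\X)\subset\Y$. By Lemma \ref{limits}, $f_\eta\colon\X\to\Y$ is cellular. It equals $f$ on $\partial\X$. Its energy on the collar is $O(\eta)$, because $f|_{\partial\X}\in\W(\partial\X)$. Hence $f_\eta\to f$ uniformly and in $\W$. Now apply Theorem \ref{main} to $f_\eta$.
\end{proof}

Let $\X$ and $\Y$ be Lipschitz domains, and let $\varphi\colon\partial\X\to\partial\Y$ be a homeomorphism of class $\W(\partial\X)$. Denote by $\mathscr C_p(\varphi)$ the class of $\W$ mappings $\overline\X\to\overline\Y$ that equal $\varphi$ on $\partial\X$ and are uniform limits of homeomorphisms of $\overline\X$ onto $\overline\Y$. The approximating homeomorphisms are not required to have any regularity. Denote by $\mathscr H_p(\varphi)$ the subclass of homeomorphisms. Consider
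\[
\mathscr E[h]=\int_\X\mathbf E(x,h,Dh)\,dx ,
\]
where $\mathbf E$ is continuous on $\overline\X\times\overline\Y\times\R^{3\times3}$, quasiconvex in the last variable, and satisfies $|L|^p\leqslant\mathbf E(x,y,L)\leqslant M(1+|L|^p)$ for some constant $M$.

\begin{theorem}
Let $2<p<\infty$, and suppose that $\mathscr C_p(\varphi)$ is not empty. Then $\mathscr H_p(\varphi)$ is not empty, and
\[
\inf_{\mathscr C_p(\varphi)}\mathscr E=\inf_{\mathscr H_p(\varphi)}\mathscr E .
\]
If $p\geqslant3$, the infimum on the left is attained.
\end{theorem}

\begin{proof}
The equality follows from Theorem \ref{bdry}, since $\mathscr E$ is continuous under strong convergence. Let $p\geqslant3$. Extend the mappings of a minimizing sequence to the outer collar by $T_t(x)\mapsto S_t(\varphi(x))$, $t<0$. The extensions have bounded energy and obey the maximum principle. The classical oscillation estimate on spheres makes them equicontinuous on $\overline\X$. A subsequence converges uniformly and weakly to a member of $\mathscr C_p(\varphi)$. This limit is a minimizer, by lower semicontinuity \cite{AF}.
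\end{proof}

\subsection{Closed manifolds}

\begin{theorem}
Let $\mathscr X$ and $\mathscr Y$ be smooth closed Riemannian 3-manifolds, and let $2<p<\infty$. Every cellular mapping in $\W(\mathscr X,\mathscr Y)$ is a uniform and strong limit of homeomorphisms of class $\W$.
\end{theorem}

\begin{proof}
Cover $\mathscr Y$ by finitely many balls $B_i$, each relatively compact in a larger coordinate ball $B_i^+$. For a cellular $g$, the set $g^{-1}(B_i^+)$ is homeomorphic to $\R^3$ by Theorem \ref{AS}. It is therefore diffeomorphic to $\R^3$, by the uniqueness of smooth structures in dimension three. So Theorem \ref{main}, in its localized form, applies to $g$ over $B_i$. It makes $g$ injective over $B_i$ and changes no other fiber. Do this for each $i$ in turn.
\end{proof}

\section{Afterword}

Three questions are not settled here. The first concerns the range $1\leqslant p\leqslant2$. There a cellular Sobolev mapping need not be differentiable almost everywhere, and the proof of Proposition \ref{ball} breaks down. The second is whether Theorem \ref{bdry} holds without the assumption on $f|_{\partial\X}$. This would be needed to treat traction free problems as in \cite{IO}. The third concerns stored energies that blow up as the Jacobian tends to zero. Strong convergence in $\W$ does not control such energies.

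\end{document}
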